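# The maximal gradient of the torsion function: the sharp planar constant, and uniqueness of the optimal shape in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best constant in $\|\nabla u_\Omega\|_\infty\le c\,|\Omega|^{1/2}$ for the torsion function of a planar convex domain, and we find the unique optimal shape. Both are expressed through the second Dirichlet eigenfunction of the half-Laplacian on an interval. The constant is $0.358127\ldots$, and the optimal boundary is exactly $C^{1,1/2}$. In every dimension we prove that the maximizer is unique under a volume constraint and under a perimeter constraint. We also obtain an explicit stability estimate for volume and the optimal regularity $C^{1,1}$ for perimeter.

## 1. Introduction

Let $d\ge2$. For a bounded open set $\Omega\subset\mathbb R^d$, let $u_\Omega$ solve $-\Delta u_\Omega=1$ with zero Dirichlet data, extended by zero outside $\Omega$. A *convex body* is a nonempty bounded open convex set. Let $G$ be the volume $V$ or the perimeter $P$, and let $m=d$ or $m=d-1$ be its degree of homogeneity. Put
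$$C_G=\sup\big\{\|\nabla u_\Omega\|_\infty\,G(\Omega)^{-1/m}:\ \Omega\subset\mathbb R^d\text{ a convex body}\big\}.$$
When $d=2$ we write $c_*$ for $C_V$.

### Previous results

- Beck et al. [3] proved $c_*\le(2\pi)^{-1/2}=0.3989\ldots$. Hoskins and Steinerberger [9] showed that this bound is strict and found numerically a domain with ratio about $0.358126$. They asked for a description of the extremal domains, and whether these are smooth.
- Burdzy, Ftouhi and Mariano [6] proved that planar maximizers exist for both constraints, are $C^1$, and have a segment in their boundary.
- Van den Berg, Bucur and Nahon [4] extended this to all dimensions. They also proved that some volume maximizer, and every perimeter maximizer, is rotationally symmetric.

These works leave open the value of $c_*$, the optimal shape, uniqueness (even in the plane), and regularity beyond $C^1$.

### New results

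Let $\Lambda=(-d^2/ds^2)^{1/2}$ on $\mathbb R$, with quadratic form $\mathcal E(Y)=\|\Lambda^{1/2}Y\|_2^2$. Consider the eigenvalue problem
$$\Lambda\varphi=\lambda\varphi\ \text{ in }(-1,1),\qquad \varphi=0\ \text{ outside }(-1,1).$$
Its second eigenvalue $\lambda_2$ is simple, with an odd eigenfunction $\varphi_2$ that is positive on $(0,1)$ [2, §5]. The two-sided bounds of [11] give
$$2.7547547<\lambda_2<2.7547548.\tag{1}$$
Set $Y_*(s)=\int_s^1\varphi_2$, and scale $\varphi_2$ so that $\int Y_*^2=2/\lambda_2$.

**Theorem 1 (solution of the planar area problem).**

**(a)** The sharp constant is
$$c_*=\frac{\|Y_*\|_2}{\sqrt{2\lambda_2}\,\|Y_*\|_1},\qquad\text{and}\qquad 0.358127<c_*<0.358128 .$$

**(b)** Up to rigid motions there is exactly one maximizer of unit area. Its boundary consists of the arc
$$s\longmapsto\Big(\lambda_2\int_0^s\big(c_*-Y_*(t)\big)\,dt,\ \ Y_*(s)\Big),\qquad -1<s<1,$$
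and the segment joining its endpoints. The segment has length $1/c_*-2\lambda_2c_*\approx0.8192$.

**(c)** The arc is real analytic. The whole boundary is $C^{1,1/2}$, and is not $C^{1,\beta}$ for any $\beta>1/2$.

**(d)** The number $2c_*$ is the sharp constant in the fractional Nash inequality
$$\|Y\|_2^2\le 2c_*\,\|Y\|_1\,\mathcal E(Y)^{1/2},\qquad Y\in L^1(\mathbb R)\cap H^{1/2}(\mathbb R),\tag{2}$$
and equality holds for $Y_*$.

For the second theorem, let $\mathbb H=\{x_d>0\}$ and $e=(0,\dots,0,1)$. For a bounded open set $\Omega\subset\mathbb H$ put
$$F(\Omega)=\limsup_{t\downarrow0}\frac{u_\Omega(te)}{t} .$$
A convex body $\Omega$ is in *standard position* if $\Omega\subset\mathbb H$, $0\in\partial\Omega$ and $F(\Omega)=\|\nabla u_\Omega\|_\infty$. Every convex body can be put in standard position by a rigid motion [4, Theorem 1].

**Theorem 2 (all dimensions).** Let $d\ge2$ and $G\in\{V,P\}$.

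**(a)** There is exactly one maximizer $K_G$ in standard position with $G(K_G)=1$. In particular, all maximizers are similar and rotationally symmetric.

**(b)** Every bounded open set $\Omega\subset\mathbb H$ with $|\Omega|=1$, convex or not, satisfies
$$F(\Omega)\le C_V\Big(1-\frac{d-1}{d^2}\,|\Omega\setminus K_V|^2\Big).$$

**(c)** Every bounded open set $\Omega\subset\mathbb H$ with $P(\Omega)=1$ satisfies $F(\Omega)\le C_P$. The boundary of $K_P$ is $C^{1,1}$ but not $C^2$. Its part in $\mathbb H$ is $C^\infty$, with mean curvature bounded below by a positive constant.

For convex bodies in standard position, (b) is a stability estimate for $\|\nabla u_\Omega\|_\infty$. We do not obtain formulas for $C_P$, or for $C_V$ when $d\ge3$.

### Tools and method

Call a bounded open set $\Omega\subset\mathbb H$ *based* if it contains $B_r(0)\cap\mathbb H$ for some $r>0$. Then $u_\Omega$ is smooth up to the boundary near $0$, and $F(\Omega)=\partial_du_\Omega(0)$. We use two further known results.

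- **(K1)** For $G=V$ and $G=P$, maximizers exist. A maximizer in standard position is based and of class $C^1$ [4, Theorem 4].
- **(K2)** On a convex body, $\sqrt{u_\Omega}$ is concave (Makar-Limanov for $d=2$; see [10] for all $d$).

We first show that a convex maximizer solves an overdetermined boundary problem. We work at extreme points and then propagate along faces, an idea taken from the Bernoulli problem [8]. Next we use the dilates of the maximizer to bound $F$ on all competitors, in the spirit of Lavrentiev's comparison principle. In the plane, a conformal map converts the problem into (2), whose Euler–Lagrange equation is linear. The compactly supported extremal $Y_*$ is a nonlocal analogue of the one found by Carlen and Loss [7] for the classical Nash inequality.

## 2. Boundary slopes and the Poisson kernel

Let $K$ be a convex body, let $z\in\partial K$, and fix a ball $B$ centred at $z$. Call $v$ *admissible for $K$* if it is nonnegative, bounded and continuous in $B$, vanishes off $K$, and satisfies $-\Delta v\equiv0$ or $-\Delta v\equiv1$ in $K\cap B$. For torsion functions, the next lemma is essentially contained in [4].

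**Lemma 1.** Let $v$ be admissible for $K$.

(a) The function $v$ is Lipschitz near $z$. There is a number $Dv(z)\ge0$ such that, for every inner unit normal $\nu$ at $z$,
$$v(z+x)=Dv(z)\,(x\cdot\nu)_++o(|x|).$$
In particular $Dv(z)=0$ if the normal is not unique.

(b) Let convex bodies $K_j\subset K$ converge to $K$. Let $v_j\le v$ be admissible for $K_j$, and let $x_j\in K_j$ tend to $z$. Then
$$\limsup_j\frac{v_j(x_j)}{\operatorname{dist}(x_j,\partial K_j)}\le Dv(z).$$
In particular $Dv$ is upper semicontinuous on $\partial K\cap B$.

*Proof.* We use a standard barrier estimate. Let $w$ be continuous on $\{|x|\le r,\ x\cdot\nu\ge0\}$ with $-\Delta w\le1$ inside. If $w\le0$ on the flat side and $w\le a$ everywhere, where $a\ge0$, then
$$w(t\nu)\le C_d\,t\,(a/r+r),\qquad 0<t<r.\tag{3}$$

Since $-\Delta v\le1$ in $B$, applying (3) at nearest boundary points gives $v\le C\operatorname{dist}(\cdot,\partial K)$ near $z$. By interior gradient estimates, $v$ is Lipschitz near $z$.

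Hence every sequence $r_k\downarrow0$ has a subsequence along which $v(z+r_kx)/r_k$ converges locally uniformly. The limit is nonnegative and Lipschitz, is harmonic in the tangent cone, and vanishes outside that cone. If the cone is a half-space, the limit is $\beta(x\cdot\nu)_+$ for some $\beta\ge0$, by reflection and Liouville's theorem. Otherwise the cone lies in a wedge of opening less than $\pi$. The limit then vanishes by the Phragmén–Lindelöf principle, and we put $\beta=0$.

We prove (b) with any such $\beta$ in place of $Dv(z)$. Write $x_j=z_j+t_j\nu_j$, where $z_j$ is a nearest point of $\partial K_j$ and $\nu_j$ is the inner unit normal there. Along a subsequence, $\nu_j$ tends to an inner normal $\nu$ of $K$ at $z$. Given $\varepsilon>0$, choose $r=r_k<\varepsilon$ such that
$$v(z+x)\le\beta(x\cdot\nu)_++\varepsilon r\qquad(|x|\le2r).$$
For large $j$, estimate (3) applies to $v_j(z_j+x)-\beta\,x\cdot\nu_j$ with normal $\nu_j$ and $a=2\varepsilon r$. It gives $v_j(x_j)/t_j\le\beta+3C_d\varepsilon$, as required.

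Finally, suppose another sequence $r_j'$ gives a slope $\beta'>0$. Taking $K_j=K$, $v_j=v$ and $x_j=z+r_j'\nu$ shows $\beta'\le\beta$. So all sequences give the same slope, which proves (a). ∎

From now until the end of Section 3, $K$ is a based convex body. Write $\Gamma=\partial K\cap\mathbb H$, and call $\partial K\setminus\Gamma$ the *base*. Let $n$ be the outer unit normal and $S$ the surface measure. The only outer normal at $0$ is $-e$, so $y\cdot n>0$ for $y\in\Gamma$.

Let $p_{\mathbb H}(x)=c_dx_d/|x|^d$ be the Poisson kernel of $\mathbb H$ with pole $0$. The Poisson kernel of $K$ with pole $0$ is $p_K=p_{\mathbb H}-w_0$. Here $w_0\in C(\overline K)$ is harmonic, equals $p_{\mathbb H}$ on $\Gamma$, and vanishes on the base. We extend $p_K$ by zero.

If $\mathcal G_K$ is the Green function, the maximum principle shows that $\mathcal G_K(\cdot,te)/t\to p_K$ uniformly away from $0$ as $t\downarrow0$. The kernel $p_K$ is positive in $K$, increases with $K$, and satisfies $p_{tK}(tx)=t^{1-d}p_K(x)$.

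**Lemma 2.** Let $w$ be the harmonic function in $K$ with bounded Borel data $\phi$ on $\Gamma$ and zero data on the base. Then
$$\partial_dw(0)=\int_\Gamma\phi\,Dp_K\,dS .$$

*Proof.* Away from $te$, the measure $\Delta\mathcal G_K(\cdot,te)$ is the harmonic measure $\omega_{te}$. Thus $\omega_{te}/t\to\Delta p_K$ weakly in $\mathbb R^d\setminus\{0\}$.

Since $p_K$ is locally Lipschitz there, we have $\Delta p_K(B_r(z))\le Cr^{d-1}$ locally. So $\Delta p_K$ is absolutely continuous with respect to $S$. By the blow-up in Lemma 1(a), its density is $Dp_K$.

This proves the formula for $\phi\in C_c(\Gamma)$. Both sides are continuous under bounded pointwise convergence of $\phi$; for the left side, use odd reflection near $0$. The general case follows. ∎

## 3. The product of the two slopes

Define
$$g=Du_K\cdot Dp_K\qquad\text{on }\partial K\setminus\{0\}.$$
This function is upper semicontinuous, hence bounded away from the point $0$.

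Every $x\in\mathbb H$ can be written uniquely as $x=ty$ with $t>0$ and $y\in\Gamma$. In these coordinates $dx=t^{d-1}(y\cdot n)\,dS(y)\,dt$. Put $\rho(x)=t$, and extend $g$ to $\mathbb H$ by $g(ty)=t^{1-d}g(y)$.

**Lemma 3 (a linear upper bound for $F$).** Every bounded open set $\Omega\subset\mathbb H$ satisfies
$$F(\Omega)\le\int_\Omega g\,dx .\tag{4}$$
Moreover,
$$F(K)=\int_\Gamma g\;y\cdot n\,dS=\int_Kg\,dx.\tag{5}$$

*Proof.* For $y\in\Gamma$ and $s\downarrow t>0$, Lemma 1(a) gives
$$\frac{u_{sK}(ty)}{s-t}=\frac{s^2u_K(ty/s)}{s-t}\longrightarrow t\,Du_K(y)\,y\cdot n .\tag{6}$$
Since $u_K$ is Lipschitz, these quotients are bounded, uniformly in $y$ and locally uniformly in $s,t$.

Lemma 2, applied to $u_{sK}-u_K$ with $s>1$, gives $(s-1)F(K)=\int_\Gamma u_{sK}\,Dp_K\,dS$. Letting $s\downarrow1$ proves (5).

Now suppose that $\Omega$ is based, and put $\Omega_t=\Omega\cap tK$. For $s>t$, let $w$ be harmonic in $tK$, with data $\mathbf 1_\Omega u_{sK}$ on $t\Gamma$ and zero on the base. For each smooth open set $U\Subset\Omega_s$, the maximum principle in $U\cap tK$ gives $u_U\le u_{\Omega_t}+w$. Exhausting $\Omega_s$, we get $u_{\Omega_s}\le u_{\Omega_t}+w$ in $\Omega_t$. By Lemma 2 and scaling,
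$$0\le F(\Omega_s)-F(\Omega_t)\le\frac1t\int_\Gamma\mathbf 1_\Omega(ty)\,u_{sK}(ty)\,Dp_K(y)\,dS(y).$$
Thus $t\mapsto F(\Omega_t)$ is locally Lipschitz, and by (6),
$$\frac{d}{dt}F(\Omega_t)\le\int_\Gamma\mathbf 1_\Omega(ty)\,g(y)\,y\cdot n\,dS\qquad\text{for a.e. }t.$$
We have $F(\Omega_t)\le tF(K)\to0$ as $t\to0$, and $\Omega_t=\Omega$ for large $t$. Integrating in $t$ gives (4).

For general $\Omega$, apply this to $\Omega\cup\varepsilon K$ to get $F(\Omega)\le\int_\Omega g\,dx+\varepsilon F(K)$, and let $\varepsilon\to0$. ∎

**Lemma 4 (convexity on faces).** Let $\Sigma$ be the intersection of $\overline K$ with a supporting hyperplane at a point of $\Gamma$. Then $0\notin\Sigma$, and $1/g:\Sigma\to(0,\infty]$ is convex.

*Proof.* We have $0\notin\Sigma$ because the only supporting hyperplane at $0$ is $\partial\mathbb H$.

*Step 1: $1/p_K$ is convex in $K$.* This is closely related to Borell's concavity theorem for Green functions [5]. We prove it by the convex envelope method of [1].

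Put $v=1/p_K$ in $K$, $v(0)=0$, and $v=+\infty$ elsewhere. Then $v$ is lower semicontinuous and $\Delta v=2|\nabla v|^2/v$ in $K$. Its convex envelope is
$$\tilde v(x)=\min\Big\{\sum\theta_iv(x_i):\ x=\sum\theta_ix_i,\ \theta_i>0,\ \sum\theta_i=1\Big\}.$$
It is lower semicontinuous, and it is infinite outside the convex set $K\cup\{0\}$.

The function $1/p_{\mathbb H}=(|x|^{d/2})^2/(c_dx_d)$, given the value $0$ at $0$, is convex on $\mathbb H\cup\{0\}$ and lies below $v$. Hence $\tilde p=1/\tilde v$ satisfies $p_K\le\tilde p\le p_{\mathbb H}$ in $K$. It follows that $\tilde p-p_K$ tends to zero at every point of $\partial K$. At $0$ this holds because $w_0(0)=0$, and elsewhere because $\tilde v\to\infty$.

Fix $x\in K$, a minimizing representation of $x$, and a subgradient $\xi$ of $\tilde v$ at $x$. The corresponding affine function touches $v$ from below at each $x_i$. So $\nabla v(x_i)=\xi$ whenever $x_i\ne0$. Put $c_i=v(x_i)/\tilde v(x)$. Then $\sum\theta_ic_i=1$, and $c_i=0$ if $x_i=0$. The function
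$$\psi(y)=\sum\theta_i\,v\big(x_i+c_i(y-x)\big)$$
is therefore smooth near $x$ and touches $\tilde v$ from above at $x$. Moreover
$$\nabla\psi(x)=\xi,\qquad\Delta\psi(x)=\sum_{x_i\neq0}\theta_ic_i^2\,\frac{2|\xi|^2}{v(x_i)}=\frac{2|\xi|^2}{\psi(x)} .$$
Thus $1/\psi$ touches $\tilde p$ from below at $x$ and has zero Laplacian there. As $x$ is arbitrary, the continuous function $\tilde p$ is subharmonic. The maximum principle gives $\tilde p=p_K$.

*Step 2.* Let $z=\sum\theta_iz_i$ be a convex combination in $\Sigma$. We may assume that all $g(z_i)>0$. Let $\nu$ be the inner unit normal of the hyperplane, and put
$$a_i=Du_K(z_i),\quad q_i=Dp_K(z_i)^{-1/2},\quad \bar a=\sum\theta_ia_i,\quad\bar q=\sum\theta_iq_i .$$
Apply (K2) at the points $z_i+ta_i\nu$ and let $t\downarrow0$. This gives $\sqrt{Du_K(z)\,\bar a}\ge\bar a$, so $Du_K(z)\ge\bar a$. In the same way, Step 1 at the points $z_i+tq_i\nu$ gives $1/Dp_K(z)\le\bar q^{\,2}$. By the Cauchy–Schwarz inequality,
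$$\frac1{g(z)}\le\frac{\bar q^{\,2}}{\bar a}\le\sum\theta_i\frac{q_i^2}{a_i}=\sum\frac{\theta_i}{g(z_i)}.\qquad∎$$

**Lemma 5 (small cuts).** Let $z\in\partial K\setminus\{0\}$ and $\gamma>g(z)$. There is an open ball $U$ centred at $z$, with $0\notin\overline U$, such that
$$F(K)-F(K')\le\gamma\,|K\setminus K'|$$
for every convex body $K'$ with $K\setminus U\subset K'\subset K$.

*Proof.* Write $\gamma=ab$ with $a>Du_K(z)$ and $b>Dp_K(z)$. If $U$ is small enough, every convex body $A$ with $K\setminus U\subset A\subset K$ satisfies
$$u_A\le a\operatorname{dist}(\cdot,\partial A),\qquad p_A\le b\operatorname{dist}(\cdot,\partial A)\qquad\text{in }A\cap U.$$
Otherwise a sequence of shrinking balls would contradict Lemma 1(b). In particular, $Dp_A\le b$ on $\partial A\cap U$.

Let $A_0=K'$ and $A_s=K\cap(K'+B_s(0))$ for $s>0$. If $0\le s<s'$, each point of $K\cap\partial A_s$ lies in $U$ and is within distance $s'-s$ of $\partial A_{s'}$. Lemma 2 in $A_s$ gives
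$$0\le F(A_{s'})-F(A_s)=\int_{K\cap\partial A_s}u_{A_{s'}}\,Dp_{A_s}\,dS\le\gamma\,(s'-s)\,S(K\cap\partial A_s).$$
These areas are at most $P(K)$, so $s\mapsto F(A_s)$ is Lipschitz. Integrating its derivative and using the coarea formula proves the lemma. ∎

In Sections 4 and 5, $K$ is a fixed maximizer in standard position with $G(K)=1$. By (K1) it exists and is based. Put $\kappa=C_G/m=F(K)/m$. Every based convex body $K'$ satisfies $F(K')\le C_G\,G(K')^{1/m}$. By concavity of $t^{1/m}$,
$$F(K)-F(K')\ge\kappa\,\big(G(K)-G(K')\big).\tag{7}$$

## 4. Proof of Theorem 2 for volume

Let $z$ be an extreme point of $\overline K$; note that $z\neq0$. Let $K'$ be the interior of the convex hull of $\overline K\setminus B_r(z)$. This hull is compact and omits $z$, so $|K\setminus K'|>0$. Taking $r$ small and comparing (7) with Lemma 5, we get $g(z)\ge\kappa$.

Every point of $\Gamma$ is a convex combination of extreme points of $\overline K$ that lie in its face. By Lemma 4, $g\ge\kappa$ on $\Gamma$. On the other hand, (5) and the divergence theorem give
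$$\int_\Gamma g\;y\cdot n\,dS=F(K)=\kappa d=\kappa\int_\Gamma y\cdot n\,dS .$$
Hence $g=\kappa$ almost everywhere on $\Gamma$. Inequality (4) becomes
$$F(\Omega)\le\frac{C_V}{d}\int_\Omega\rho^{1-d}\,dx .$$

Let $|\Omega|=1$ and $\alpha=|\Omega\setminus K|$. The integrand decreases with $\rho$, and $|\{\rho<t\}|=t^d$. So the integral does not decrease if we replace $\Omega\cap K$ by $\{\rho^d<1-\alpha\}$ and $\Omega\setminus K$ by $\{1\le\rho^d<1+\alpha\}$. Therefore
$$\frac{F(\Omega)}{C_V}\le(1-\alpha)^{1/d}+(1+\alpha)^{1/d}-1\le1-\frac{d-1}{d^2}\,\alpha^2 .$$
The last step uses $\binom{1/d}{2j}<0$ for $j\ge1$. This proves (b).

If $\Omega$ is a maximizer of unit volume in standard position, then $\alpha=0$. Both sets are open and convex, so $\Omega=K$. In particular, $K$ is invariant under all orthogonal maps fixing $e$. ∎

## 5. Proof of Theorem 2 for perimeter

Let $h$ be the support function of $K$. By Aleksandrov's theorem, $h$ has a second-order expansion at almost every unit vector $n$. For such $n$, the point $\nabla h(n)$ is an exposed point of $\overline K$, and we put $R(n)=\nabla^2h(n)|_{n^\perp}\ge0$. Mean curvature means the sum of the principal curvatures.

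**Step 1. For such $n$, the matrix $R(n)$ is positive definite and**
$$\kappa\operatorname{tr}R(n)^{-1}\le g(\nabla h(n)).\tag{8}$$

Let $z=\nabla h(n)$, $0<\varepsilon<1$ and $A=(R(n)+\varepsilon I)^{-1}$. Write points as $x=z+\xi-tn$ with $\xi\perp n$. For $x\in\overline K$ and small $\eta\perp n$,
$$\xi\cdot\eta-t\le h(n+\eta)-z\cdot(n+\eta)\le\tfrac12\,\eta\cdot A^{-1}\eta .$$
Taking $\eta=A\xi$ gives $t\ge\frac12\xi\cdot A\xi$ on $\overline K\cap\overline{B_r(z)}$ for some $r>0$. So the convex function
$$\phi(x)=\tfrac{1-\varepsilon}{2}\,\xi\cdot A\xi-t$$
is negative on this set except at $z$, where it vanishes.

The sets $E_\delta=K\cap\overline{B_r(z)}\cap\{\phi\ge-\delta\}$ have positive volume and shrink to $z$ as $\delta\downarrow0$. For small $\delta$, the set $K'=K\setminus E_\delta$ is convex. Indeed, if a segment with endpoints in $K'$ meets $\overline{B_r(z)}$, then $\phi<-\delta$ at both ends of the intersection, and hence all along it.

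The unit field $\nabla\phi/|\nabla\phi|$ is the outer normal of $K'$ on $K\cap\partial K'$. By the divergence theorem,
$$P(K)-P(K')\ge\int_{E_\delta}\operatorname{div}\frac{\nabla\phi}{|\nabla\phi|}\,dx=\big((1-\varepsilon)\operatorname{tr}A+o(1)\big)|E_\delta| .$$
Now (7) and Lemma 5 give $\kappa(1-\varepsilon)\operatorname{tr}A\le g(z)$. Letting $\varepsilon\to0$ proves the claim.

**Step 2. The boundary $\partial K$ is $C^{1,1}$.**

Let $\chi_j$ be smooth probability densities on $SO(d)$ whose supports shrink to the identity. Then $h_j(x)=\int h(Ox)\chi_j(O)\,dO$ is smooth away from $0$. It is the support function of a convex body $K_j$, and $K_j\to K$. Define $R_j$ from $h_j$ as above. Dominated convergence, and Fatou's lemma applied to second differences, give
$$\nabla h_j(n)=\int O^T\nabla h(On)\,\chi_j\,dO,\qquad R_j(n)\ge\int O^TR(On)O\,\chi_j\,dO>0 .$$
So $K_j$ is smooth, and its mean curvature $H_j$ at $\nabla h_j(n)$ equals $\operatorname{tr}R_j(n)^{-1}$.

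On positive definite matrices, the function
$$R\mapsto\frac1{\operatorname{tr}R^{-1}}=\min\{\operatorname{tr}(ZRZ):Z=Z^T,\ \operatorname{tr}Z=1\}$$
is increasing and concave. Hence (8) implies
$$\frac1{H_j(\nabla h_j(n))}\ge\kappa\int\frac{\chi_j(O)}{g(\nabla h(On))}\,dO.\tag{9}$$

Exposed points stay away from $0$, so $g$ is bounded on them. By (9), the principal curvatures of the $K_j$ are uniformly bounded. Therefore $\partial K$ is $C^{1,1}$, and local graph representations of $\partial K_j$ converge in $C^1$ and weak-$*$ in $W^{2,\infty}$. In these charts $H_j$ converges weak-$*$ to the mean curvature $H$ of $\partial K$.

By boundary regularity and Hopf's lemma, $g$ is now positive and locally Hölder continuous on $\partial K\setminus\{0\}$.

**Step 3. We have $g=\kappa H$ on $\Gamma$.**

Let $z_j\in\partial K_j$ tend to $z\in\Gamma$. The normals $n_j$ at $z_j$ tend to $n(z)$. Let $\mu_j$ be the image of $\chi_j\,dO$ under $O\mapsto\nabla h(On_j)$. Every weak limit $\mu$ of the $\mu_j$ is supported in the face of $\overline K$ with normal $n(z)$. It has barycentre $z$, by the formula for $\nabla h_j$. Lemma 4 and Jensen's inequality give $\int g^{-1}d\mu\ge1/g(z)$. By (9),
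$$\limsup_j\kappa H_j(z_j)\le g(z).$$
Since the $H_j$ are uniformly bounded and converge weak-$*$, it follows that $\kappa H\le g$ a.e. on $\Gamma$.

On the base $y\cdot n=0$. So Minkowski's integral formula and (5) give
$$\kappa\int_\Gamma H\;y\cdot n\,dS=\kappa(d-1)P(K)=F(K)=\int_\Gamma g\;y\cdot n\,dS .$$
Thus $g=\kappa H$ a.e. on $\Gamma$.

Since $g$ is Hölder continuous, Schauder theory shows that $\Gamma$ is $C^{2,\beta}$ for some $\beta>0$. If $\Gamma$ is $C^{k,\beta}$, then $g$ is $C^{k-1,\beta}$, and so $\Gamma$ is $C^{k+1,\beta}$. Hence $\Gamma$ is smooth. Finally, $H\ge\kappa^{-1}\min_{\overline\Gamma}g>0$ on $\Gamma$, while $H=0$ in the interior of the base. So $\partial K$ is not $C^2$.

**Step 4. The inequality and uniqueness.**

The unit field $N=\nabla\rho/|\nabla\rho|$ is smooth in $\mathbb H$, and $\operatorname{div}N(ty)=H(y)/t>0$. Let $d\sigma=\operatorname{div}N\,dx$. By Step 3 and Minkowski's formula,
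$$g\,dx=\kappa\rho^{2-d}\,d\sigma,\qquad\sigma(K)=P(K)=1 .$$

Let $\Omega\subset\mathbb H$ be bounded and open with $P(\Omega)=1$. Intersecting with a half-space does not increase perimeter. Applying the divergence theorem in $\Omega\cap\{x_d>\varepsilon\}$ and letting $\varepsilon\to0$, we get
$$\sigma(\Omega)\le1-\int_{\partial^*\Omega\cap\mathbb H}(1-N\cdot n_\Omega)\,dS\le1,\tag{10}$$
where $\partial^*\Omega$ is the reduced boundary. The function $\rho^{2-d}-1$ is nonnegative in $K$ and nonpositive outside $K$. So (4), (10) and (5) give
$$\frac{F(\Omega)}\kappa\le\sigma(\Omega)+\int_\Omega(\rho^{2-d}-1)\,d\sigma\le1+\int_K(\rho^{2-d}-1)\,d\sigma=\frac{F(K)}\kappa .$$
This completes (c).

Suppose that $\Omega$ is a convex maximizer in standard position. Then $\sigma(\Omega)=1$, so (10) gives $n_\Omega=N$ a.e. on the connected Lipschitz hypersurface $\partial\Omega\cap\mathbb H$. The tangential gradient of $\rho$ vanishes there, so $\rho$ equals a constant $t$ on it. Since $\Omega$ is based and convex, $\Omega=tK$. Comparing perimeters gives $t=1$. ∎

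## 6. The planar problem

Now $d=2$ and $\mathbb H\subset\mathbb C$. For real $Y\in C_c(\mathbb R)$ put
$$f_Y(w)=\frac1\pi\int_{\mathbb R}\frac{Y(s)}{s-w}\,ds .$$
Its imaginary part is the Poisson extension $\Pi Y$, and $\mathcal E(Y)=\int_{\mathbb H}|\nabla\Pi Y|^2$.

**Lemma 6.** Let $0\le Y\in C_c(\mathbb R)$, and suppose that $f_Y$ is bounded and injective on $\mathbb H$. Then $\Omega=f_Y(\mathbb H)$ is based, and
$$|\Omega|=\mathcal E(Y),\qquad F(\Omega)=\frac{\int Y^2}{2\int Y}.$$

*Proof.* Since $\Pi Y>0$, we have $\Omega\subset\mathbb H$. Near $\infty$, the map $f_Y$ is holomorphic and real on the real axis, with
$$f_Y(w)=-\frac{\int Y}{\pi w}+O(|w|^{-2}).$$
So $\Omega$ is based. The area formula follows from $|f_Y'|=|\nabla\Pi Y|$.

The function $U=\frac12\big(\Pi(Y^2)-(\Pi Y)^2\big)$ satisfies $-\Delta U=|f_Y'|^2$ and tends to zero on $\mathbb R\cup\{\infty\}$. Hence $U=u_\Omega\circ f_Y$. As $t\to\infty$,
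$$U(it)\sim\frac{\int Y^2}{2\pi t},\qquad f_Y(it)\sim\frac{i\int Y}{\pi t}.$$
This gives the formula for $F$. ∎

### Proof of inequality (2)

First let $Y\in C_c^\infty(\mathbb R)$ be nonzero, even, and nonincreasing on $(0,\infty)$. Then $f_Y$ is bounded, and $wf_Y'(w)=f_{sY'}(w)$ has negative imaginary part in $\mathbb H$. Thus the derivative of $\zeta\mapsto f_Y(\exp\zeta)$ has negative imaginary part in the convex strip $0<\operatorname{Im}\zeta<\pi$. Integration along segments shows that this map is injective (the Noshiro–Warschawski argument). Lemma 6 and Theorem 2(b), rescaled, now give (2).

For general $Y$, replace $Y$ by the symmetric decreasing rearrangement of $|Y|$. This does not increase $\mathcal E$ [12, Lemma 7.17]. Then pass to $(Y-\varepsilon)_+$ and convolve with a symmetric decreasing mollifier. These operations increase neither $\mathcal E$ nor the $L^1$ norm, and the resulting functions approximate $Y$ in $L^2$. So (2) holds in general.

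### Identification of the maximizer

Let $K=K_V$. By Theorem 2, it is symmetric about the imaginary axis, so its base is a segment $[-\ell,\ell]$. Let $f:\mathbb H\to K$ be the conformal map with $f(\infty)=0$ and $f(\mp1)=\pm\ell$. Write $f=X+iY$ on $\mathbb R$.

By symmetry, $X$ is odd and $Y$ is even. The function $Y$ is continuous and is positive exactly on $(-1,1)$. By convexity of $K$, it is nonincreasing on $(0,1)$. Also $f=f_Y$, because both have imaginary part $\Pi Y$ and vanish at infinity. Lemma 6 gives
$$\mathcal E(Y)=1,\qquad\int Y^2=2c_*\int Y .\tag{11}$$
So $Y$ attains equality in (2). Varying $Y$ by functions in $C_c^\infty(-1,1)$, we obtain
$$\Lambda Y=\lambda\,(Y-c_*)\ \text{ in }(-1,1),\qquad\text{where }\lambda=\frac2{\int Y^2}.\tag{12}$$
The Cauchy–Riemann equations give $X'=-\Lambda Y$ in distributions. Hence
$$X'=\lambda\,(c_*-Y)\quad\text{in }(-1,1).\tag{13}$$

Let $\Phi$ be a primitive of $f$. By (13), the holomorphic function $\Phi'-i\lambda\Phi-\lambda c_*w$ has constant real part on $(-1,1)$. It extends across this interval by Schwarz reflection. Solving the linear differential equation for $\Phi$ shows that $f$ extends too. Moreover $f'\ne0$ on $(-1,1)$, since a zero would produce an interior angle of at least $2\pi$. So $\Gamma$ is an analytic arc.

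Since $K$ is $C^1$, near $\pm\ell$ its boundary is the graph of a $C^1$ function $\psi$ with $\psi'(\pm\ell)=0$. By (13), $X'$ is bounded on $(-1,1)$. Therefore $Y'=\psi'(X)X'\to0$ at $\pm1$, and $Y\in C^1(\mathbb R)$.

The function $\varphi=-Y'$ is thus continuous and odd. It is nonnegative on $(0,1)$ and zero outside $(-1,1)$. Differentiating (12) gives $\Lambda\varphi=\lambda\varphi$ in $(-1,1)$.

We use two results of Ros-Oton and Serra. Let $v\in H^{1/2}(\mathbb R)$ vanish outside $(-1,1)$, with $\Lambda v$ bounded in $(-1,1)$.

- The function $v$ belongs to $C^{1/2}(\mathbb R)$, and $b=\lim_{s\uparrow1}v(s)/\sqrt{1-s}$ exists [13].
- If $v$ is an odd eigenfunction with eigenvalue $\lambda$, the Pohozaev identity [14] reads $\lambda\int v^2=\frac\pi2b^2$. In particular $b\neq0$.

The $H^{1/2}$ solution of $\Lambda v=\lambda\varphi$ with zero exterior data is continuous, so it equals $\varphi$ by the maximum principle. Thus $\varphi$ is a Dirichlet eigenfunction. Since $\int\varphi\varphi_2>0$, we have $\lambda=\lambda_2$, and $\varphi$ is a positive multiple of $\varphi_2$. By (12), $\int Y^2=2/\lambda_2$. Therefore
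$$Y=Y_* .$$

This completes (d), and (11) gives the formula in (a). Equation (13) gives the parametrization in (b). Since $\int Y_*=1/(\lambda_2c_*)$, the base has length
$$2\ell=X(-1)-X(1)=\frac1{c_*}-2\lambda_2c_* .$$

For (c), note that $X$ is $C^2$ on $[-1,1]$ and $X'(\pm1)=\lambda_2c_*\neq0$. Near the ends of the arc, $\psi'(X(s))=-\varphi_2(s)/X'(s)$, while $\psi'=0$ on the base. By the two results above, $\psi'$ is $C^{1/2}$. On the curved side, $|\psi'|$ is comparable to the square root of the distance to $\pm\ell$. This proves (c).

## 7. The numerical enclosure

It remains to prove the bounds in Theorem 1(a). Expand an even function supported in $[-1,1]$ as $Y(\cos\theta)=\sum_{k\text{ odd}}a_k\sin k\theta$. Then
$$\int Y=\frac\pi2a_1,\qquad\mathcal E(Y)=\frac\pi2\sum ka_k^2,\qquad\int Y^2=\langle Ta,a\rangle,$$
where
$$T_{jk}=\int_0^\pi\sin j\theta\,\sin k\theta\,\sin\theta\,d\theta=\frac1{1-(j-k)^2}-\frac1{1-(j+k)^2}.$$
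The energy formula holds because the Joukowski map turns $\Pi Y$ into $\sum a_kr^k\sin k\theta$ on a half-disc. Since $\sin\theta\le1$, we have $T\le\pi/2$ on $\ell^2$.

Put $\tau=\pi/(2\lambda_2)$. By (1), $0.57021275<\tau<0.57021278$. Define
$$Q(a)=\int Y^2-\frac{\mathcal E(Y)}{\lambda_2}=\langle Ta,a\rangle-\tau\sum ka_k^2 .$$
Let $a^*$ represent the multiple of $Y_*$ with $a_1^*=1$. For this function $Q(a^*)=\frac12\int Y^2$, so the formula for $c_*$ gives
$$c_*^2=\frac{4\,Q(a^*)}{\pi^2\lambda_2}.\tag{14}$$

By density, the weak form of (12) holds for all $H^{1/2}$ test functions supported in $[-1,1]$. So $a^*$ is a critical point of $Q$ on $\{a_1=1\}$. If $b_1=0$, then
$$Q(b)\le-\sum_{k\ge3}w_kb_k^2,\qquad w_k=k\tau-\frac\pi2>0 .$$
Hence $a^*$ maximizes $Q$ on $\{a_1=1\}$. For any finitely supported $a$ with $a_1=1$, expanding $Q(a+b)$ and completing squares gives
$$Q(a)\le Q(a^*)\le Q(a)+\sum_{k\ge3}\frac{r_k^2}{w_k},\qquad r_k=(Ta)_k-\tau ka_k .\tag{15}$$

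Take the following vector, with $a_k=0$ for $k\ge9$. The entries $(Ta)_k$ are rational and are shown to within $10^{-9}$.

| $k$ | $a_k$ | $(Ta)_k$ | upper bound for $\lvert r_k\rvert$ | lower bound for $w_k$ |
|---|---|---|---|---|
| 1 | $1$ | $1.441972063$ | – | – |
| 3 | $-0.4146$ | $-0.709221472$ | $10^{-5}$ | $0.139$ |
| 5 | $0.0511$ | $0.145792652$ | $1.1\cdot10^{-4}$ | $1.28$ |
| 7 | $-0.002$ | $-0.007932539$ | $6\cdot10^{-5}$ | $2.42$ |

We have $\langle Ta,a\rangle=1.74348115\ldots$ and $\sum ka_k^2=1.52876353$. Thus $0.8717606<Q(a)<0.8717608$.

By Parseval's identity,
$$\sum_k(Ta)_k^2=\frac\pi2\int_0^\pi Y(\cos\theta)^2\sin^2\theta\,d\theta=\frac{\pi^2}{16}\big(2+1.4146^2+0.4657^2+0.0531^2+0.002^2\big),$$
which equals $2.60359748\ldots$. The four tabulated entries contribute more than $2.6035969$. Hence $\sum_{k\ge9}r_k^2<6\cdot10^{-7}$. Since $w_k>3.56$ for $k\ge9$, the error sum in (15) is less than $2\cdot10^{-7}$. Therefore
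$$0.8717606<Q(a^*)<0.8717610 .$$
By (1) and (14), $0.1282550<c_*^2<0.1282552$. This gives $0.358127<c_*<0.358128$ and completes the proof of Theorem 1. ∎
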